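\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{quest}[thm]{Question}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bD}{\mathbb{D}}
\newcommand{\bH}{\mathbb{H}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Homeo}{\mathrm{Homeo}}

\title{On flat sphere bundles over homology four-spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Freedman asked whether the Hopf fibration $\bS^3\to\bS^7\to\bS^4$ becomes flat after it is pulled back along a degree one map from a homology $4$-sphere. We show that it does, and that so does every oriented $\bS^3$-bundle over $\bS^4$. The holonomy acts by homeomorphisms, and the homology sphere is smooth and has zero simplicial volume. The proof applies the Mather--Thurston theorem on the orbit space of a free action, which produces flat bundles over manifolds whose second homology can be removed by surgery on tori.
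\end{abstract}
\maketitle

\section{Introduction}
Let $G=\Homeo_+(\bS^3)$ be the group of orientation-preserving homeomorphisms of the $3$-sphere, and let $G^{\delta}$ be the same group made discrete. An oriented $\bS^3$-bundle over a manifold $B$ is \emph{flat} if it is induced by a representation $\pi_1(B)\to G^{\delta}$. Flatness is a strong condition on the base. For instance, Hirsch and Thurston (\cite{HT75}) showed that the real Euler class of a flat sphere bundle vanishes when $\pi_1(B)$ is amenable. On the other hand, a theorem of Thurston (\cite{Thu74}) implies that every bundle with closed manifold fiber over a closed manifold is bordant to a flat one. That theorem says nothing about the topology of the new base.

Freedman (\cite{Fre23}) proposed that the bordism can be taken to be a \emph{semi-s-cobordism}. This is a cobordism $W$ from $B$ to $B'$ for which $B\hookrightarrow W$ is a simple homotopy equivalence. The manifold $B'$ then has the homology of $B$, but it may have a much larger fundamental group. Freedman proved this for $3$-dimensional bases, and in dimensions at least $5$ it is a consequence of homology surgery (see \cite{HV78} and the account in \cite[Section 6]{Nar24}). Dimension $4$ remained open, and he singled out the following case (\cite[Question 3.12]{NY25}).

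\begin{quest}[Freedman]
Is there a homology $4$-sphere $H$, with a degree one map $H\to\bS^4$, over which the Hopf fibration $\bS^3\to\bS^7\to\bS^4$ becomes flat?
\end{quest}

We give a positive answer for all $\bS^3$-bundles. We write $\|X\|$ for the simplicial volume of $X$.

\begin{thm}\label{main}
For every oriented $\bS^3$-bundle $\xi$ over $\bS^4$, there are a smooth integral homology $4$-sphere $H$ with $\|H\|=0$ and a degree one map $f\colon H\to\bS^4$ such that $f^*\xi$ is flat.
\end{thm}

\begin{rem}
The same holds for linear $\bS^n$-bundles over $\bS^4$ when $n\geq 4$. Indeed, $\pi_3(\SO(4))\to\pi_3(\SO(n+1))$ is onto, and the fiberwise join of a flat bundle with a trivial one is flat.
\end{rem}

As a consequence, Freedman's proposal holds for spin $\bS^3$-bundles over any oriented $4$-manifold.

\begin{cor}\label{ssc}
Let $\xi$ be an oriented $\bS^3$-bundle with $w_2(\xi)=0$ over a closed connected oriented smooth $4$-manifold $B$. There is a smooth semi-s-cobordism $W$ from $B$ to a manifold $B'$ with $\|B'\|=\|B\|$ such that the extension of $\xi$ over $W$ is flat on $B'$.
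\end{cor}

Monod and Nariman (\cite{MN23}) proved that the Euler class $e$ and the Pontryagin class $p_1$ are unbounded classes of $G^{\delta}$, although they are weakly bounded in the cases treated by Maruyama (\cite{Mar26}). In view of the unboundedness, Nariman asked whether the simplicial volume of the new base in Thurston's theorem can be bounded independently of the bundle (\cite[Question 3.13]{NY25}). Theorem~\ref{main} answers this question too.

\begin{cor}\label{volume}
There is a constant $C$ such that every oriented $\bS^3$-bundle over a closed oriented smooth $4$-manifold is bordant to a flat bundle over a manifold of simplicial volume at most $C$.
\end{cor}

\subsection*{Free actions and the shape of the base}
One step of our proof resembles the method by which Nariman (\cite{Nar26}) answered Haefliger's question on the powers of the Euler class. He uses the Mather--Thurston theorem equivariantly: given a free action on the fiber, he solves the formal problem on the orbit space and pulls back an invariant solution. Applied to $\mathrm{SU}(2)$ acting on itself, this shows that the Hopf fibration is bordant to a smooth flat bundle, again over an unknown base.

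We use invariance to control the base. A dilation $\gamma$ acts freely on $\bS^3$ minus two points. If we apply Thurston's theorem on the orbit space, we get flat bundles over $3$-manifolds $N$ whose holonomy commutes with $\gamma$, and hence flat bundles over $N\times\bS^1$. The homology of $N$ can be simplified by Dehn surgery, so the four-dimensional difficulty does not arise. These bundles realize $p_1$, but they have a section. To realize the Euler class, we also use the free Hopf action of the circle and a Schottky group. Let $F$ be a torus with an open disk removed.

\begin{thm}\label{blocks}\leavevmode
\begin{enumerate}
\item There are a homology $3$-sphere $N$ and a flat $\bS^3$-bundle over $N\times\bS^1$ whose characteristic numbers are $e=0$ and $p_1=\pm4$.
\item There are a compact oriented $3$-manifold $N$, with $\partial N=\bT^2$ and with $H_1(N;\bZ)\cong\bZ$ generated by a curve in $\partial N$, and a flat $\bS^3$-bundle with Euler number $\pm1$ over
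\[
M=(\bT^2\times F)\cup_{\bT^2\times\partial F}(N\times\partial F).
\]
As a topological bundle, it is trivial on each torus $c\times d$, where $c\subset\bT^2$ and $d\subset F$ are simple closed curves.
\end{enumerate}
\end{thm}

Both base manifolds have Euler characteristic zero. Two surgeries on tori remove the second homology of $M$. One surgery on a circle then turns each base into a homology sphere.

\subsection*{Earlier ideas that we use}
Repeating a twist infinitely often to produce an Euler class goes back to the examples in Calegari's paper on planar actions (\cite{Cal04}). Twisting along a circle action is also the source of Mann's examples for Seifert fibered manifolds (\cite{Man20}). The $3$-sphere with three holes plays a central role in \cite{MN23}. Removing a generator of $H_1$ together with a hyperbolic pair in $H_2$ by surgery on a torus is a standard device in the construction of small $4$-manifolds (see \cite{FPS07}). Lemma~\ref{dehn} is an elementary relative of Freedman's three-dimensional theorem.

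\section{Thurston's theorem in the presence of a free action}
In this section we set up the invariant form of Thurston's theorem that we need. Homology has integer coefficients, base manifolds are smooth and oriented, and bordism means oriented bordism. For a closed connected manifold $X$, let $\Homeo_0(X)$ be the identity component of its homeomorphism group.

\begin{thm}[Mather, Thurston \cite{Mat71,Thu74}; see also \cite{McD80}]\label{MT}
The homotopy fiber of $\B\Homeo_0(X)^{\delta}\to\B\Homeo_0(X)$ is acyclic.
\end{thm}

We use two more facts about closed $3$-manifolds. First, $\Homeo_0(X)$ is a simple group (\cite{And58,Fis60}). Second, by the work of Cerf and Hatcher (\cite{Cer68,Hat81,Hat83}), the natural maps
\[
\SO(4)\to G,\qquad \SO(2)\times\SO(3)\times\Omega_0\SO(3)\to\Homeo_0(\bS^1\times\bS^2)
\]
are weak equivalences. In particular, oriented $\bS^3$-bundles have integral classes $e$ and $p_1$.

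Write $\bS^3=\bR^3\cup\{\infty\}$, fix $\lambda>1$, and let $\gamma(x)=\lambda x$. The group $\langle\gamma\rangle$ acts freely on $\bR^3\setminus\{0\}$, with orbit space $Q\cong\bS^1\times\bS^2$. Let $K$ be the group of all lifts to $\bR^3\setminus\{0\}$ of elements of $\Homeo_0(Q)$. It is a covering group of $\Homeo_0(Q)$ with central kernel $\langle\gamma\rangle$. It is connected, because dilations join $\gamma$ to the identity. An element of $K$ changes $\log|x|$ by a bounded amount, so it extends to a homeomorphism of $\bS^3$ fixing $0$ and $\infty$. This gives a continuous injective homomorphism $K\to G$ whose image commutes with $\gamma$.

\begin{lem}\label{inv}
Let $\Pi$ be $G$ or $K$.
\begin{enumerate}
\item The map $\B\Pi^{\delta}\to\B\Pi$ is a homology isomorphism.
\item Suppose that a flat $\Pi$-bundle over a torus induces a topologically trivial $\bS^3$-bundle. Then it extends to a flat $\Pi$-bundle over a compact connected $3$-manifold bounded by the torus.
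\item Every element of $\Pi$ lies in the image of a homomorphism $\pi_1(\Sigma)\to\Pi^{\delta}$ for some homology $3$-sphere $\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Passing to a covering group does not change the homotopy fiber of $\B\Pi^{\delta}\to\B\Pi$. So both cases follow from Theorem~\ref{MT}.

(2) Since $\pi_2(\SO(3))=0$, the group $\pi_1(K)$ is $\bZ/2$, generated by a loop of rotations. Hence $\pi_1(K)\to\pi_1(G)$ is an isomorphism, and by the Hurewicz theorem so is $H_2(\B K)\to H_2(\B G)$. By (1), the torus represents zero in $H_2(\B\Pi^{\delta})$, which is the second bordism group of $\B\Pi^{\delta}$.

(3) The elements in question form a normal subgroup $R$, because homology spheres are closed under connected sum. The Poincar\'e sphere shows that $R$ contains the icosahedral group in $\SO(3)\subset\Pi$. As $G$ is simple, this settles the case $\Pi=G$. For $\Pi=K$, the group $R$ maps onto the simple group $\Homeo_0(Q)$, so $K/R$ is cyclic. But $K$ is perfect by (1), so $R=K$.
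\end{proof}

The next lemma is the reason why we want to work with $3$-manifolds.

\begin{lem}\label{dehn}
Let $\Pi$ be $G$ or $K$, and consider a flat $\Pi$-bundle over a compact connected $3$-manifold $N$.
\begin{enumerate}
\item If $N$ is closed, the bundle is bordant through flat $\Pi$-bundles to one over a homology sphere.
\item If $\partial N$ is a torus and $l\in H_1(\partial N)$ is primitive, the flat bundle on $\partial N$ extends over a compact connected $3$-manifold $N'$ with $\partial N'=\partial N$ such that $H_1(N')\cong\bZ$ is generated by $l$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\widehat N$ be $N$ in the first case, and the Dehn filling of $N$ along $l$ in the second. By the Lickorish--Wallace theorem (\cite{Lic62,Wal60}), surgery on some framed link $L=L_1\cup\dots\cup L_r$ turns $\widehat N$ into $\bS^3$. By general position we may assume that $L$ lies in the interior of $N$.

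Let $g_i$ be the holonomy of $L_i$. By Lemma~\ref{inv}(3), there are a flat $\Pi$-bundle over a homology sphere $\Sigma_i$ and a knot $J_i\subset\Sigma_i$ with holonomy $g_i^{-1}$. Give $J_i$ its Seifert framing and take connected sums of pairs. We obtain a framed link $L'$ in $N\#\Sigma_1\#\cdots\#\Sigma_r$ whose components $L_i\#J_i$ have trivial holonomy. So the flat bundle extends over the trace of the surgery on $L'$. Let $N'$ be the result of this surgery.

The exterior of $L'$ is obtained from that of $L$ by gluing on the exteriors of the $J_i$ along meridional annuli. The exterior of $J_i$ has the homology of its annulus, and the Seifert longitude is null-homologous in it. Thus surgery on $L'$ gives the same first homology as surgery on $L$. In the second case, this says that $N'$ is the exterior of a knot with meridian $l$ in a homology sphere, which proves (2). In the first case, $N'$ is a homology sphere, and $N'\#(-\Sigma_1)\#\cdots\#(-\Sigma_r)$ is bordant to $N$ through flat bundles.
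\end{proof}

\section{Flat bundles with invariant holonomy}
In this section we prove Theorem~\ref{blocks}, starting with the easier part.

\begin{proof}[Proof of Theorem~\ref{blocks}(1)]
Let $A\colon\bS^2\times\bR/\bZ\to\SO(3)$ be the collapse map to $\bS^3$ followed by a generator of $\pi_3(\SO(3))$. The formula
\[
\beta(z)(x)=A(z,\log_{\lambda}|x|)\,x
\]
defines a map $\beta\colon\bS^2\to K$, and hence a $K$-bundle over $\bS^3$. By Lemma~\ref{inv}(1), its class in $H_3(\B K)$ is represented by a flat $K$-bundle over a closed connected $3$-manifold $N$. By Lemma~\ref{dehn}(1), we may take $N$ to be a homology sphere.

Since $\gamma$ is central, there is a continuous homomorphism $K\times\bZ\to G$ sending $(k,j)$ to $k\gamma^j$. It gives a flat $\bS^3$-bundle over $N\times\bS^1$, and also a bundle $E$ over $\bS^3\times\bS^1$. These two bundles have the same characteristic numbers.

Let $V$ be the rank $3$ vector bundle over $\bS^3\times\bR/\bZ$ with clutching function $A$. It is pulled back by a map of degree $\pm1$ from the generator of $\pi_4(\B\SO(3))$, so its Pontryagin number is $\pm4$. Remove from $E$ the two sections given by $0$ and $\infty$. Let $\theta\in\bR$ be the coordinate on the universal cover of the base circle, with its direction chosen so that $t=\log_{\lambda}|x|-\theta$ is a well-defined function on what remains. The level set of $t$ is the unit sphere bundle of the pull-back of $V$ by $(y,\theta)\mapsto(y,\theta+t)$. Parallel transport in $V$ identifies these levels with each other. Hence $E$ is the sphere bundle of $V\oplus\bR$, and it has $e=0$ and $p_1=\pm4$.
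\end{proof}

\begin{proof}[Proof of Theorem~\ref{blocks}(2)]
We construct commuting actions of $\pi_1(F)$ and $\bZ^2$ on $\bS^3$, close up the base, and then compute the Euler number.

\medskip\noindent\emph{The Schottky group.}
Give $F$ a hyperbolic metric with geodesic boundary. Three disjoint geodesic arcs orthogonal to $\partial F$ cut $F$ into two right-angled hexagons. The universal cover $\widetilde F\subset\bH^2$ is tiled by hexagons, and $\Lambda=\pi_1(F)$ permutes the tiles freely, with two orbits. Embed $\bH^2$ as a totally geodesic plane in $\bH^4$, and let $\Lambda$ act trivially on its normal directions. Then $\Lambda$ acts on $\bS^3=\partial\bH^4$ by M\"obius transformations.

A lift $\alpha$ of one of the three arcs lies in a complete geodesic of $\bH^2$. The hyperplane of $\bH^4$ orthogonal to $\bH^2$ along this geodesic has a round sphere $S_{\alpha}$ as its boundary. Any two arcs of a tile have a common perpendicular, so the spheres $S_{\alpha}$ are pairwise disjoint. The three arcs of a tile $\Delta$ cut off three disjoint closed balls, which we call the \emph{holes} of $\Delta$. Let $P_{\Delta}$ be the complement of their interiors. The pieces $P_{\Delta}$ have disjoint interiors, and they tile the domain of discontinuity of the Schottky group $\Lambda$. For every $\epsilon>0$, only finitely many of them have diameter greater than $\epsilon$.

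Orient each component $c$ of $\partial\widetilde F$ as a boundary, and let $\xi_c\in\bS^3$ be its forward endpoint. This point lies in none of the pieces. Fix a component $c_0$. After a M\"obius change of coordinates, its stabilizer is generated by a dilation $\gamma(x)=\lambda x$, and $\xi_{c_0}$ is $0$ or $\infty$. Let $K$ be the group associated with this $\gamma$.

Fix a tile $\Delta_0$, and let $\mathcal P$ be the group of homeomorphisms of $\bS^3$ that are the identity on its holes. For $f\in\mathcal P$, define $\hat f$ to be $gfg^{-1}$ on $P_{g\Delta_0}$ for each $g\in\Lambda$, and the identity elsewhere. Because the diameters of the pieces tend to zero, $\hat f$ is a homeomorphism, and $f\mapsto\hat f$ is a continuous homomorphism from $\mathcal P$ to the centralizer of $\Lambda$ in $G$. Each $\hat f$ fixes the points $\xi_c$, fixes every $S_{\alpha}$ pointwise, and preserves both balls bounded by $S_{\alpha}$. An isotopy from the identity to $f$ in $\mathcal P$ induces an isotopy of $Q$. So $\hat f\in K$ whenever $f$ lies in the identity component of $\mathcal P$.

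\medskip\noindent\emph{The twists.}
Write $(\theta,x)\mapsto\theta\cdot x$ for the free Hopf action of $\bR/\bZ$ on $\bS^3$, and let $\pi\colon\bS^3\to\bS^2$ be its orbit map. Choose small round balls $D_1,D_2,D_3$ with disjoint images in $\bS^2$. For $i=1,2$, choose a smooth function $h_i$ on $\bS^2$ that equals $1$ near $\pi(D_i)$. We require the supports of $h_1$ and $h_2$ to be disjoint from each other and from $\pi(D_3)$. The flows
\[
\varphi^i_s(x)=\bigl(s\,h_i(\pi(x))\bigr)\cdot x
\]
commute, and their time-one maps $\tau_i=\varphi^i_1$ are the identity on all three balls.

\begin{claim}
Each $\tau_i$ is isotopic to the identity relative to $D_1\cup D_2\cup D_3$.
\end{claim}

By symmetry we may take $i=1$. Let $U=\bS^3\setminus(D_2\cup D_3)$. By the isotopy extension theorem, it suffices to show that $s\mapsto\varphi^1_s|_{D_1}$ is a null-homotopic loop of embeddings of $D_1$ in $U$. The space of orientation-preserving embeddings is equivalent to the oriented frame bundle of $U$. This has the same fundamental group as the oriented frame bundle $\SO(4)$ of $\bS^3$. Our loop corresponds to the loop of scalar matrices in $\mathrm{U}(2)$, which is twice a generator of $\pi_1(\mathrm{U}(2))$. It is therefore trivial in $\pi_1(\SO(4))=\bZ/2$, and the claim follows.

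Number the holes of $\Delta_0$ in the cyclic order given by the orientation of $\partial\Delta_0$. Identify them with $D_1,D_2,D_3$ by an orientation-preserving diffeomorphism of $\bS^3$. Then $\tau_1$ and $\tau_2$ become commuting elements of the identity component of $\mathcal P$.

\medskip\noindent\emph{The base.}
The elements $\hat\tau_1,\hat\tau_2\in K$ define a flat bundle $E_0\to\bT^2$. They commute with $\Lambda$, so $\Lambda$ acts on $E_0$, and we obtain a flat bundle over $\bT^2\times F$.

The holonomy of $E_0$ is the identity on any piece belonging to the second orbit of tiles. So the structure group of $E_0$ reduces to the group of homeomorphisms of a ball relative to its boundary. This group is contractible by the Alexander trick, and so $E_0$ is topologically trivial. By Lemmas~\ref{inv}(2) and~\ref{dehn}(2), $E_0$ extends to a flat $K$-bundle over a $3$-manifold $N$ as in the statement. Since $\gamma$ centralizes $K$, we get a flat bundle over $N\times\partial F$. Gluing the two parts gives a flat bundle $E\to M$.

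The holonomy of $E$ on a torus $c\times d$ is a pair $(\hat f,g)$, with $g\in\Lambda$ and with $f$ in the identity component of $\mathcal P$. It can be deformed to $(1,g)$ through commuting pairs. So $E|_{c\times d}$ is pulled back from an oriented bundle over a circle, and it is trivial.

\medskip\noindent\emph{The Euler number.}
We build a section of $E$ and compute the obstruction to completing it. Over $N\times\partial F$, we take the section given by the point $\xi_{c_0}$, which is fixed by $K$.

For $Y\subset F$, a section of $E$ over $\bT^2\times Y$ is a $\Lambda$-equivariant map from the preimage of $Y$ in $\widetilde F$ to the space of sections of $E_0$. A point of $\bS^3$ fixed by $\hat\tau_1$ and $\hat\tau_2$ gives a section of $E_0$, which we denote by the same letter. An invariant closed ball gives a subbundle of $E_0$ with contractible fiber. Any two sections of this subbundle are joined by a path of sections of it, uniquely up to homotopy. We call this a path \emph{in} the ball.

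Over $\bT^2\times\partial F$, our section sends each component $c$ of $\partial\widetilde F$ to $\xi_c$. Choose points $x_{\alpha}\in S_{\alpha}$ equivariantly. An arc $\alpha$ joins two components $c$ and $c'$, which cross it in opposite directions. So $\xi_c$ and $\xi_{c'}$ lie on opposite sides of $S_{\alpha}$. We extend the section equivariantly over the arcs: along $\alpha$, it runs from $\xi_c$ to $x_{\alpha}$ in one ball bounded by $S_{\alpha}$, and then from $x_{\alpha}$ to $\xi_{c'}$ in the other. It remains to extend the section over two copies of $\bT^2\times\Delta$, one for each orbit of tiles. The Euler number is the sum of the two obstructions
\[
o(\Delta)\in H^4(\bT^2\times\Delta,\bT^2\times\partial\Delta;\bZ)\cong\bZ.
\]

Let $\Delta$ be a tile, with arcs $\alpha_i$ and holes $D_i$ numbered cyclically by $i\in\bZ/3$. Put $x_i=x_{\alpha_i}$, and let $D_i'$ be the complement of the interior of $D_i$. The side of $\Delta$ leading from $\alpha_{i-1}$ to $\alpha_i$ lies on a component of $\partial\widetilde F$ whose forward endpoint $\xi_i$ belongs to $D_i$. As we go around $\partial\Delta$, the section therefore runs from $x_i$ to $\xi_{i+1}$ in $D'_i$, and then from $\xi_{i+1}$ to $x_{i+1}$ in $D_{i+1}\subset D_i'$. Thus the loop of sections over $\partial\Delta$ is a concatenation $\omega_1\omega_2\omega_3$, where
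\[
\omega_i\ \text{ is a path from } x_i \text{ to } x_{i+1} \text{ in } D_i'.
\]

Let $E_{\Delta}\to\bT^2$ be the flat bundle whose holonomy agrees with that of $E_0$ on $P_{\Delta}$ and is the identity on the holes. The holes are contractible, so there is a fiberwise map $E_0\to E_{\Delta}$ that is the identity on $P_{\Delta}$ and sends each hole into itself. It has degree one on the fibers and preserves the above description of the loop. So we may compute $o(\Delta)$ in $E_{\Delta}$. In a trivialization of $E_{\Delta}$, it is, up to sign, the degree of the map $\bT^2\times\partial\Delta\to\bS^3$ defined by $\omega_1\omega_2\omega_3$.

If $\Delta$ is not in the orbit of $\Delta_0$, then $E_{\Delta}$ has trivial holonomy. We can choose the $\omega_i$ independent of the point of $\bT^2$, and so $o(\Delta)=0$.

For $\Delta=\Delta_0$, we trivialize $E_{\Delta}$ using $\varphi^1_s\varphi^2_t$ over the point $(s,t)\in\bT^2$. The holes become $s\cdot D_1$, $t\cdot D_2$ and $D_3$, and the sections $x_i$ become $s\cdot x_1$, $t\cdot x_2$ and $x_3$. We compute the degree at a point $q$ in the interior of $D_3$, and we identify $\bS^3\setminus\{q\}$ with $\bR^3$.

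The path $\omega_3$ misses $q$. For $\omega_1$, pick $a$ in the interior of $D_1$, and view $\omega_1$ as a map $\bT^2\times[0,1]\to\bS^3$ transverse to $q$. It satisfies $\omega_1(s,t,r)\neq s\cdot a$. Hence the Gauss map
\[
(s,t,r)\longmapsto\frac{\omega_1(s,t,r)-s\cdot a}{|\omega_1(s,t,r)-s\cdot a|}\in\bS^2
\]
is defined away from $\omega_1^{-1}(q)$. On a small sphere around a point of $\omega_1^{-1}(q)$, its degree is the local degree of $\omega_1$, up to a sign that does not depend on the point. So the signed count of $\omega_1^{-1}(q)$ is, up to sign, the difference between the degrees of the Gauss map at $r=1$ and at $r=0$. At $r=0$ the Gauss map depends only on $s$, and its degree is zero. At $r=1$ its degree is the linking number of the Hopf fibers through $a$ and $x_2$, which is $\pm1$. The same argument applies to $\omega_2$, with a point of $t\cdot D_2$ in place of $s\cdot a$. There both ends depend only on $t$, and the count is zero. We conclude that $o(\Delta_0)=\pm1$, so $E$ has Euler number $\pm1$.
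\end{proof}

\section{Surgery to a homology sphere}
We now modify the two bases by bordisms of flat bundles, which do not change the characteristic numbers. We use the following properties of simplicial volume in dimension $4$.
\begin{itemize}
\item It is additive under connected sum, and $\|X\|$ equals the $\ell^1$-seminorm of the image of $[X]$ in $H_4(\B\pi_1(X);\bR)$ (\cite{Gro82}).
\item It is subadditive under gluing along boundary components with amenable fundamental group (\cite{Gro82,BBF14}).
\item It vanishes for closed manifolds with a non-trivial smooth circle action (\cite{Yan82}). The relative simplicial volume of $Y\times\bS^1$ also vanishes, because this manifold has a self-map of degree $2$.
\end{itemize}

\begin{lem}\label{loop}
Let $X$ be a closed connected $4$-manifold with $H_1(X)\cong\bZ$, $\chi(X)=0$ and $\|X\|=0$. Every flat $\bS^3$-bundle over $X$ is bordant through flat bundles to one over a homology sphere $H$ with $\|H\|=0$.
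\end{lem}

\begin{proof}
Let $c$ be a loop generating $H_1(X)$, with holonomy $g$. By Lemma~\ref{inv}(3), there is a flat bundle over a homology $3$-sphere $\Sigma$ in which some loop has holonomy $g^{-1}$. Let $\Sigma^{\circ}$ be the complement of an open ball in $\Sigma$, and put $Z=\partial(\Sigma^{\circ}\times\bD^2)$. Then $Z$ is a homology $4$-sphere with a non-trivial circle action. It carries a flat bundle that extends over $\Sigma^{\circ}\times\bD^2$, and it contains a loop $c'$ with holonomy $g^{-1}$.

The flat bundle over $X_1=X\#Z$ is bordant to the given one. We have $\chi(X_1)=0$ and $\|X_1\|=0$. The loop $cc'$ generates $H_1(X_1)$ and has trivial holonomy. Let $H$ be the result of surgery on an embedded representative of it. The flat bundle extends over the trace of this surgery. Since $H_1(H)=0$ and $\chi(H)=2$, Poincar\'e duality shows that $H$ is a homology sphere.

The trace is obtained from $H\times[0,1]$ by attaching a $3$-handle, so it has the same fundamental group as $H$. Hence the class of $H$ in $H_4(\B\pi_1(H);\bR)$ is the image of $[X_1]$, and $\|H\|\leq\|X_1\|=0$.
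\end{proof}

\begin{lem}\label{tori}
The flat bundle over $M$ in Theorem~\ref{blocks}(2) is bordant through flat bundles to one over a closed connected manifold $X$ with $H_1(X)\cong\bZ$, $\chi(X)=0$ and $\|X\|=0$.
\end{lem}

\begin{proof}
Choose coordinates $\bT^2=\bS^1\times\bS^1$ in which the first factor $l$ generates $H_1(N)$ and the second factor $m$ is null-homologous in $N$. Let $u$ and $v$ be simple closed curves in the interior of $F$ that meet transversely in one point. By the Mayer--Vietoris sequence, $H_1(M)\cong\bZ^3$ has basis $l,u,v$. Also $\chi(M)=0$.

Let $l_1$ and $l_2$ be disjoint parallel copies of $l$, and consider the disjoint tori
\[
T_1=l_1\times u,\qquad T_2=l_2\times v.
\]
We give them product tubular neighborhoods $T_i\times\bD^2$ that are invariant under rotation in the direction of $l$. Let $M^{\circ}$ be the complement of the interiors of these neighborhoods. The torus $m\times v$ has intersection number $\pm1$ with $T_1$ and $0$ with $T_2$, and for $m\times u$ it is the other way around. The exact sequence of the pair $(M,M^{\circ})$ then shows that $H_1(M^{\circ})\to H_1(M)$ is an isomorphism. In particular, the meridians of $T_1$ and $T_2$ are null-homologous in $M^{\circ}$.

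The bundle is topologically trivial on $T_i$. By Lemmas~\ref{inv}(2) and~\ref{dehn}(2), applied to $\Pi=G$, it extends as a flat bundle over a $3$-manifold $N_i$ with $\partial N_i=T_i$, such that $H_1(N_i)\cong\bZ$ is generated by $l_i$. So there are integers $k_1$ and $k_2$ such that $u+k_1l_1$ and $v+k_2l_2$ generate the kernels of $H_1(T_1)\to H_1(N_1)$ and $H_1(T_2)\to H_1(N_2)$.

The flat bundle on $T_i\times\bD^2$ is pulled back from $T_i$, and hence extends over $N_i\times\bD^2$. Attach $N_1\times\bD^2$ and $N_2\times\bD^2$ to $M\times[0,1]$ along $T_1\times\bD^2\times\{1\}$ and $T_2\times\bD^2\times\{1\}$. This is a bordism of flat bundles from $M$ to
\[
X=M^{\circ}\cup(N_1\times\bS^1)\cup(N_2\times\bS^1).
\]
By the Mayer--Vietoris sequence,
\[
H_1(X)\cong\bZ\langle l,u,v\rangle/\langle u+k_1l,\ v+k_2l\rangle\cong\bZ.
\]
Finally, $M^{\circ}\cap(\bT^2\times F)$ is the product of $l$ with the exterior of a two-component link in $m\times F$. So $X$ is glued along $3$-tori from four pieces, each of which is the product of a circle and a compact $3$-manifold. Therefore $\chi(X)=0$ and $\|X\|=0$.
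\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The numbers $(e,p_1)$ identify the group $\pi_3(\SO(4))$ of oriented $\bS^3$-bundles over $\bS^4$ with the lattice
\[
L=\{(a,b)\in\bZ^2 : b\equiv 2a \bmod 4\}
\]
(see \cite{Mil56}). If $H$ is a homology $4$-sphere and $f\colon H\to\bS^4$ has degree one, obstruction theory shows that $f^*$ is a bijection on isomorphism classes of oriented $\bS^3$-bundles. So bundles over $H$ are also classified by their numbers $(e,p_1)\in L$.

Let $L'\subset L$ be the set of pairs realized by flat bundles over smooth homology spheres of zero simplicial volume. Connected sum and reversal of the orientation of the base show that $L'$ is a subgroup. By Theorem~\ref{blocks}(1) and Lemma~\ref{loop}, it contains $(0,4)$. By Theorem~\ref{blocks}(2) and Lemmas~\ref{tori} and~\ref{loop}, it contains a pair of the form $(1,b)$. These two elements generate $L$, so $L'=L$.
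\end{proof}

\begin{proof}[Proof of Corollary~\ref{ssc}]
The space $\B\mathrm{Spin}(4)$ is $3$-connected. So $\xi$ is the pull-back of a bundle $\xi_0$ over $\bS^4$ by a degree one map $B\to\bS^4$. Apply Theorem~\ref{main} to $\xi_0$ to obtain $H$. By a theorem of Kervaire (\cite{Ker69}), $H$ bounds a smooth contractible $5$-manifold. Let $W$ be the boundary connected sum of this manifold with $B\times[0,1]$, taken along $B\times\{1\}$. Then $W$ is a semi-s-cobordism from $B$ to $B'=B\#H$, and $\|B'\|=\|B\|$.

The extension of $\xi$ over $W$ restricts on $B'$ to the pull-back of $\xi_0$ by a degree one map. By Hopf's degree theorem, this map is homotopic to the collapse $B'\to H$ followed by $f$. So the restriction is flat.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{volume}]
The bordism group $\Omega^{\SO}_4(\B G)$ is finitely generated of rank $3$. Modulo torsion, it is detected by the signature and the numbers $e$ and $p_1$. The classes represented by flat bundles over manifolds of zero simplicial volume form a subgroup. It contains the trivial bundle over $\mathbb{CP}^2$ and the bundles of Theorem~\ref{main}, so it has finite index. By Lemma~\ref{inv}(1), the map $\B G^{\delta}\to\B G$ induces an isomorphism on bordism groups. Hence each of the finitely many cosets contains a flat bundle. Choose one in each coset, and let $C$ be the largest simplicial volume of their bases.
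\end{proof}

\begin{rem}
Our holonomy is only continuous, as in the setting of Freedman's question. We do not know whether the Hopf fibration becomes flat with \emph{smooth} holonomy over some homology $4$-sphere, although by \cite{Nar26} it does so up to bordism. Our argument also leaves open Freedman's proposal over $4$-manifolds for $\bS^3$-bundles with $w_2\neq0$ and for general fibers.
\end{rem}

\begin{thebibliography}{BBF+14}

\bibitem[And58]{And58} R.~D. Anderson, \emph{The algebraic simplicity of certain groups of homeomorphisms}, Amer. J. Math. 80 (1958), 955--963.

\bibitem[BBF+14]{BBF14} M.~Bucher, M.~Burger, R.~Frigerio, A.~Iozzi, C.~Pagliantini and M.~B. Pozzetti, \emph{Isometric embeddings in bounded cohomology}, J. Topol. Anal. 6 (2014), 1--25.

\bibitem[Cal04]{Cal04} D.~Calegari, \emph{Circular groups, planar groups, and the Euler class}, Geom. Topol. Monogr. 7 (2004), 431--491.

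\bibitem[Cer68]{Cer68} J.~Cerf, \emph{Sur les diff\'eomorphismes de la sph\`ere de dimension trois $(\Gamma_4=0)$}, Lecture Notes in Math. 53, Springer, 1968.

\bibitem[Fis60]{Fis60} G.~M. Fisher, \emph{On the group of all homeomorphisms of a manifold}, Trans. Amer. Math. Soc. 97 (1960), 193--212.

\bibitem[FPS07]{FPS07} R.~Fintushel, B.~D. Park and R.~J. Stern, \emph{Reverse engineering small $4$-manifolds}, Algebr. Geom. Topol. 7 (2007), 2103--2116.

\bibitem[Fre23]{Fre23} M.~Freedman, \emph{Controlled Mather--Thurston theorems}, in Essays in Geometry, EMS Press, 2023.

\bibitem[Gro82]{Gro82} M.~Gromov, \emph{Volume and bounded cohomology}, Publ. Math. Inst. Hautes \'Etudes Sci. 56 (1982), 5--99.

\bibitem[Hat81]{Hat81} A.~Hatcher, \emph{On the diffeomorphism group of $S^1\times S^2$}, Proc. Amer. Math. Soc. 83 (1981), 427--430.

\bibitem[Hat83]{Hat83} A.~Hatcher, \emph{A proof of the Smale conjecture, $\mathrm{Diff}(S^3)\simeq O(4)$}, Ann. of Math. 117 (1983), 553--607.

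\bibitem[HT75]{HT75} M.~Hirsch and W.~Thurston, \emph{Foliated bundles, invariant measures and flat manifolds}, Ann. of Math. 101 (1975), 369--390.

\bibitem[HV78]{HV78} J.-C. Hausmann and P.~Vogel, \emph{The plus construction and lifting maps from high dimensional manifolds}, Proc. Sympos. Pure Math. 32, Part 1 (1978), 67--76.

\bibitem[Ker69]{Ker69} M.~Kervaire, \emph{Smooth homology spheres and their fundamental groups}, Trans. Amer. Math. Soc. 144 (1969), 67--72.

\bibitem[Lic62]{Lic62} W.~B.~R. Lickorish, \emph{A representation of orientable combinatorial $3$-manifolds}, Ann. of Math. 76 (1962), 531--540.

\bibitem[Man20]{Man20} K.~Mann, \emph{Unboundedness of some higher Euler classes}, Algebr. Geom. Topol. 20 (2020), 1221--1234.

\bibitem[Mar26]{Mar26} S.~Maruyama, \emph{Weak boundedness of characteristic classes for foliated sphere bundles}, arXiv:2612.03386.

\bibitem[Mat71]{Mat71} J.~Mather, \emph{The vanishing of the homology of certain groups of homeomorphisms}, Topology 10 (1971), 297--298.

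\bibitem[McD80]{McD80} D.~McDuff, \emph{The homology of some groups of diffeomorphisms}, Comment. Math. Helv. 55 (1980), 97--129.

\bibitem[Mil56]{Mil56} J.~Milnor, \emph{On manifolds homeomorphic to the $7$-sphere}, Ann. of Math. 64 (1956), 399--405.

\bibitem[MN23]{MN23} N.~Monod and S.~Nariman, \emph{Bounded and unbounded cohomology of homeomorphism and diffeomorphism groups}, Invent. Math. 232 (2023), 1439--1475.

\bibitem[Nar24]{Nar24} S.~Nariman, \emph{Foliations and diffeomorphism groups}, arXiv:2401.04047.

\bibitem[Nar26]{Nar26} S.~Nariman, \emph{On invariants of foliated sphere bundles}, arXiv:2308.16310.

\bibitem[NY25]{NY25} S.~Nariman and M.~Yazdi, \emph{Problem list on foliations and diffeomorphism groups}, arXiv:2503.18274.

\bibitem[Thu74]{Thu74} W.~Thurston, \emph{Foliations and groups of diffeomorphisms}, Bull. Amer. Math. Soc. 80 (1974), 304--307.

\bibitem[Wal60]{Wal60} A.~H. Wallace, \emph{Modifications and cobounding manifolds}, Canad. J. Math. 12 (1960), 503--528.

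\bibitem[Yan82]{Yan82} K.~Yano, \emph{Gromov invariant and $S^1$-actions}, J. Fac. Sci. Univ. Tokyo Sect. IA Math. 29 (1982), 493--501.

\end{thebibliography}
\end{document}
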